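\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{oss}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Co}{\mathbf{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{\textbf{Stable minimal hypercones that do not minimize area on either side}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We address the question, raised by Chodosh--Liokumovich--Spolaor \cite{CLS}, of whether a stable minimal hypercone can fail to be area-minimizing on both of its sides. We show that this happens in $\R^{n+1}$ for every sufficiently large $n$, for a strictly stable cone with an isolated singularity. Its link consists of three nearby copies of the Clifford hypersurface $\Sp^{15}\times\Sp^{n-16}$, joined by catenoidal necks whose radius is tied to the dimension. The necks are wide enough for the cone to be stable, while the sheets are close enough for either adjacent pair to be cancelled with a gain of area. It also follows that these cones cannot occur at the peak of an optimal nested sweepout with a single peak.
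\end{abstract}

\section{Introduction}

Stable minimal hypercones are the local models for the singularities of minmax minimal hypersurfaces, just as area-minimizing hypercones are for the Plateau problem. Non-flat examples of both kinds first appear in $\R^8$, by the work of Simons \cite{Sim} and Bombieri--De Giorgi--Giusti \cite{BDG}. The two classes are different: the cone over $\Sp^1\times\Sp^5$ is stable and not area-minimizing. This cone does, however, minimize area among competitors lying on one of its two sides (see \cite{Law}, \cite{CLS}).

Minimality on one side is what allows an isolated singularity to be perturbed away by the method of Hardt--Simon \cite{HS}, see Liu \cite{Liu}. Cones that minimize on neither side are the obstruction that Chodosh--Liokumovich--Spolaor \cite{CLS} meet in their work on generic regularity for minmax hypersurfaces. They prove that, for a one-parameter minmax, the Morse index plus the number of singular points modelled on such cones is at most $1$. Li--Wang \cite{LW} get around these cones in ambient dimension $8$ by a different method. In dimensions $9$ to $11$, Caniato--Gaudet--Sarnataro--Schulze--Talipov \cite{CGSST} work under positive Ricci curvature, which excludes them.

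Whether such cones exist at all is posed as an open question in the introduction of \cite{CLS}. The recent constructions of Cui \cite{Cui} and Zhang \cite{Zha} give many new stable cones, but these are area-minimizing. We answer the question in high dimensions.

Let $\Gamma\subset\Sp^n$ be a smooth closed embedded minimal hypersurface, let $\Co\subset\R^{n+1}$ be the cone over $\Gamma$, and let $V$ be a component of $\R^{n+1}\setminus\Co$. We say that $\Co$ \textit{minimizes on the side $V$} if the perimeter of $V$ cannot be lowered by removing a bounded subset from $V$. The cone is \textit{strictly stable} if the first eigenvalue of $-\Delta_\Gamma-|A_\Gamma|^2$ is larger than $-(n-2)^2/4$.

\begin{thm}\label{thm:cone}
For every sufficiently large $n$ there exists a smooth closed connected embedded minimal hypersurface $\Gamma\subset\Sp^n$ whose cone $\Co\subset\R^{n+1}$ is strictly stable and does not minimize area on either side.
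\end{thm}

It is also conjectured in \cite{CLS} that a cone of this kind, if it exists, arises as a tangent cone of a minmax hypersurface, by analogy with the figure eight geodesic on the starfish. For our cones this picture fails. Recall that a sweepout of a closed manifold is an $L^1$-continuous path of sets of finite perimeter from the empty set to the whole manifold. The width is the infimum, over sweepouts, of the supremum of the perimeter.

\begin{thm}\label{thm:peak}
Let $\{\Omega_t\}_{t\in[0,1]}$ be a nested sweepout of a closed Riemannian manifold of dimension $n+1$. Assume that $\Omega=\Omega_{t_0}$ has stationary boundary and that $\sup_{|t-t_0|\ge\delta}\Per(\Omega_t)<\Per(\Omega)$ for every $\delta>0$. If the cone $\Co$ constructed for Theorem \ref{thm:cone} is a multiplicity-$1$ tangent cone of $\partial\Omega$ at some point, then the width is strictly less than $\Per(\Omega)$.
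\end{thm}

\begin{oss}
The threshold for $n$ in Theorem \ref{thm:cone} is not computed, and the question remains open in low dimensions, in particular in $\R^8$. Theorem \ref{thm:peak} concerns only sweepouts with a single peak. We make no claim about minmax with several parameters.
\end{oss}

\subsection{Strategy}

We look for $\Gamma$ among the hypersurfaces invariant under $O(n-15)$. The quotient is a warped product over $\Sp^{15}$ whose geometry stays bounded as $n\to\infty$. Both theorems are deduced from the following result, in which
$$h=2\int_1^\infty (r^{28}-1)^{-1/2}\,dr$$
is the height of the $15$-dimensional catenoid with waist radius $1$.

\begin{thm}\label{thm:triple}
Let $\beta$ range in a $C^\infty$-bounded set of positive functions on $[-z_0,z_0]$ with $\beta(0)=1$, $\beta'(0)=0$, $\beta''(0)=-2$. There are numbers $\tau=\tau_k\to0$, with $\tau_{k+1}/\tau_k\to1$, such that for all large $k$ the manifold $(\Sp^{15}\times(-z_0,z_0),\,dz^2+\beta^2g_{\Sp^{15}})$ contains a smooth closed connected embedded minimal hypersurface $S\subset\{|z|<2\tau\}$ with the following properties.
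\begin{description}
\item[(i)] The first eigenvalue of $-\Delta_S-|A|^2-\mathrm{Ric}(\nu,\nu)$ is at least $-15\tau^{-2}$.
\item[(ii)] There are two balls $U_1,U_2\subset\Sp^{15}$ with disjoint closures and radius $\varrho$, where $\varrho\to0$ and $\tau/\varrho\to0$, over each of which $S$ consists of three graphs. Their gradients are $o(1)$ and the gaps between consecutive graphs are $(h+o(1))\tau$.
\end{description}
All estimates are uniform in $\beta$.
\end{thm}

The dimension $15$ comes from comparing two conditions. Suppose that nearly parallel sheets in $\Sp^n$ are joined by necks modelled on the $m$-dimensional catenoid of waist radius $t$. The first eigenvalue is then at least about $-(m-1)/t^2$, so the cone is stable when $nt>2\sqrt{m-1}$. The gap between two sheets is at most about $\pi t/(m-2)$. Deleting two adjacent sheets of the cone inside the unit ball saves $2/n$ per unit area of the link, and closing the opening costs the gap. This lowers area when $nt<2(m-2)/\pi$. For $m=15$ both conditions hold with $nt=8$. With three sheets there is a thin layer on each side of the cone, so both sides fail to be minimizing.

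Opening a hole in a doubled hypersurface, and combining this with a second deformation to lower the peak of a path, is a technique of Ketover--Marques--Neves \cite{KMN} and Bellettini \cite{Bel}. Two one-sided deformations with disjoint supports are used in the same way in \cite{CLS}. We use these ideas in Section \ref{sec:end}.

The proof of Theorem \ref{thm:triple} is a gluing construction. It belongs with the doublings of Kapouleas--Yang \cite{KY} and Kapouleas--McGrath \cite{KM} and the stackings of Wiygul \cite{Wiy}; see Butscher--Pacard \cite{BP} for necks in higher dimensions. Zhang \cite[Section 4]{Zha} doubles $\Sp^2$ in the analogous quotient and lets $n\to\infty$ with the necks fixed, obtaining area-minimizing cones. Here the necks shrink as $n$ grows.

As in the work of Chu--Stern \cite{CS} on surfaces, the necks behave like electric charges, and we place them so as to maximize area. There is an additional difficulty with three sheets: necks on the same level repel each other, but necks on different levels attract. We keep the two levels apart by confining them to disjoint fixed sets of a large finite group. The remaining positions are determined by a maximization under constraints that prevent clustering. The main point is that these constraints are not active at the maximum. We prove this by moving one orbit of necks at a time, together with a discrete form of Frostman's maximum principle (for the classical one see \cite{Lan}).

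\subsection{Structure of the paper}

Section \ref{sec:prel} contains the reduction to a warped product and the facts that we need about the catenoid. In Section \ref{sec:radii} we choose the radii of the necks, given their positions. In Section \ref{sec:glue} we solve the minimal surface equation up to one force at each neck, and we estimate these forces. In Section \ref{sec:pos} we choose the positions so that the forces vanish. Section \ref{sec:end} concludes the proofs.

\section{Preliminaries}\label{sec:prel}

\subsection{Reminders: reduction to a warped product}\label{sec:red}

Write points of $\Sp^n$ as $(x\sin\phi,\,y\cos\phi)$, with $x\in\Sp^{15}$ and $y\in\Sp^{n-16}$. The minimal Clifford hypersurface is $\{\phi=\phi_0\}$, where $a:=\sin\phi_0=\sqrt{15/(n-1)}$. Put $\phi=\phi_0+as$ and $W=(\cos\phi/\cos\phi_0)^{n-16}$.

Up to a constant factor, the area of an $O(n-15)$-invariant hypersurface is the area of its profile in the metric
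$$W^{2/15}\big(ds^2+a^{-2}\sin^2\phi\;g_{\Sp^{15}}\big)=dz^2+\beta_n(z)^2g_{\Sp^{15}},\qquad dz=W^{1/15}ds,$$
where $z=0$ at $s=0$. The hypersurface is minimal if and only if its profile is minimal in this metric \cite{HL}.

The function $\beta_n^{15}$ is a constant multiple of $\sin^{15}\phi\cos^{n-16}\phi$. At $s=0$ its logarithm has first derivative $0$ and second derivative $-2(n-1)a^2=-30$. As $n\to\infty$ we have $a^{-1}\sin\phi\to1+s$ and $W\to e^{-15s-15s^2/2}$ smoothly on $|s|\le1/2$. So the functions $\beta_n$, for large $n$, satisfy the assumptions of Theorem \ref{thm:triple}.

\subsection{The catenoid}\label{sec:cat}

The catenoid of waist radius $s$ in $\R^{15}\times\R$ is the union of the graphs of $\pm F_s(r)$ over $r=|x|\ge s$, where $F_s(s)=0$ and $F_s'=((r/s)^{28}-1)^{-1/2}$. For $s$ near $1$,
\begin{equation}\label{eq:end}
F_s(r)=\frac{hs}{2}-\frac{s^{14}}{13}\,r^{-13}+O(r^{-41}),
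\end{equation}
and this expansion can be differentiated. Substituting $r^{-14}=\cos\theta$ and using $\cos\theta\ge1-2\theta/\pi$, we get
\begin{equation}\label{eq:h}
h=\frac17\int_0^{\pi/2}(\cos\theta)^{-1/14}\,d\theta\le\frac{\pi}{13}<\frac14 .
\end{equation}

Let $s=1$. The horizontal components of the normal are, up to sign, $r^{-14}x_l/r$, and they are Jacobi fields. Hence $(\Delta+|A|^2)r^{-14}=14r^{-2}\,r^{-14}$. Since $r^{-14}>0$ and $r\ge1$, it follows that
\begin{equation}\label{eq:cateig}
\int|\nabla f|^2-|A|^2f^2\ge-14\int f^2\qquad\text{for all }f\in C^1_c.
\end{equation}

\textit{Bounded Jacobi fields.} These are spanned by the translations and the dilation, as one sees by expanding in spherical harmonics. In degree $0$ the two solutions are the vertical translation and the dilation. In degree $1$ they are a horizontal translation and an unbounded rotation. In degree $\ge2$ a bounded solution decays faster than $r^{-14}$, and the maximum principle for its quotient by $r^{-14}$ shows that it vanishes.

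\subsection{Scaling and Green's function (choice of $\tau$)}

Let $\varsigma=|\Sp^{14}|$ and $\gamma=\varsigma/(30|\Sp^{15}|)$. For a large integer $k$ we define $K$, $\tau$, $R$, $\eps$ and $d$ by
$$K=k^{15},\qquad \gamma K\tau^{13}=h,\qquad R=\log(1/\tau),\qquad \eps=R^{-14},\qquad d=\frac1{k\tau}.$$
Note that $d$ is a constant multiple of $\tau^{-2/15}$.

From here until Section \ref{sec:end} we multiply all lengths by $1/\tau$, so that the necks have size about $1$. The base becomes the sphere $\Sigma\subset\mathbb C^8$ of radius $1/\tau$, with geodesic distance $|x-y|$ and open balls $B_r(x)$. We write $\jb{r}=\max\{1,r\}$ and $\jb{x-y}=\jb{|x-y|}$. The symbols $\lesssim$, $O$, $o$ and the constants $c,C$ are uniform in $k$, in $\beta$ and in the positions of the necks.

For a vertical graph $u$ with $|u|\le2$ and bounded gradient, the mean curvature is, up to sign,
$$\cL u+\cQ(u),\qquad \cL=\Delta+30\tau^2 .$$
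Here $\cQ$ is the nonlinear part of the usual minimal surface operator, which is $O(|\nabla u|^2|\nabla^2u|)$, plus terms that are $O(\tau^3+\tau^2|\nabla u|+\tau^2|\nabla^2u|)$. All terms are smooth in $(u,\nabla u,\nabla^2u)$, with the corresponding bounds on derivatives.

The eigenvalues of $-\Delta$ on $\Sp^{15}$ are $j(j+14)=0,15,32,\dots$, so $\cL$ is invertible. Let $\cL G(\cdot,p)=-\varsigma\delta_p$. With $r=|x-p|$ we have $|\nabla^jG|\lesssim r^{-13-j}$ and $G\ge-C\tau^{13}$. Moreover $G=r^{-13}/13+O(\tau^2r^{-11})$, with derivatives, for $r\le1/\tau$. By the choice of $\tau$, the mean of $G(\cdot,p)$ over $\Sigma$ is $-h/K$.

\textit{Normalized means.} For $r\le c/\tau$, let $f^r(x)$ be the mean of $f$ over $B_r(x)$, multiplied by the constant $1+O(\tau^2r^2)$ for which $f^r(x)=f(x)$ whenever $\cL f=0$ in $B_r(x)$. Then $G^r(\cdot,p)$ is non-increasing in $r$, it equals $G(\cdot,p)$ outside $B_r(p)$, and
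\begin{equation}\label{eq:mean}
G^r\le G,\qquad |G^r|\lesssim(r+|x-p|)^{-13},\qquad G-G^r\ge c|x-p|^{-13}\ \text{ in }B_{r/2}(p).
\end{equation}

\section{Configurations of necks (choice of the radii)}\label{sec:radii}

A \textit{configuration} is a set $P=P_1\cup P_2\subset\Sigma$, where each $P_i$ has $K$ points. A neck at $p\in P_i$ will join sheets $i$ and $i+1$. We put $\alpha_p=\alpha_i=e_{i+1}-e_i\in\R^3$, so that $\alpha_i\cdot\alpha_i=2$ and $\alpha_1\cdot\alpha_2=-1$. Let
$$m(r)=(r/R)^{13}+A\tau r^{14}.$$
We denote by $\cC$ the class of configurations such that
\begin{itemize}
\item distinct points of $P$ are at distance at least $R/b$;
\item $\#(P\cap B_r(x))\le2m(r)$ for all $x\in\Sigma$ and $r\ge R$;
\item after rescaling to the unit sphere, the measures $K^{-1}\sum_{p\in P_i}\delta_p$ are within $\delta$ of the uniform probability measure, in the bounded Lipschitz distance.
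\end{itemize}
Here $A$ and $b$ are large absolute constants, specified in Section \ref{sec:pos}, and $\delta$ is then fixed small. A sequence of configurations, with $k\to\infty$, is \textit{equidistributed} if both measures converge to the uniform one.

Let $P\in\cC$ and $x\in\Sigma$, and let $p$ be a point of $P$ nearest to $x$. Summing over dyadic annuli gives, for every $\rho>0$,
\begin{equation}\label{eq:sums}
\sum_{p'\ne p,\ |x-p'|\le\rho/\tau}|x-p'|^{-13}\lesssim R^{-12}+\rho,\qquad\sum_{p'\ne p}|x-p'|^{-14}\lesssim\eps .
\end{equation}

\textit{The matching condition.} A neck of waist radius $s_p$ has flux $q_p=s_p^{14}$. Away from the necks, the three heights will be $-\sum_pq_p\alpha_pG(\cdot,p)$. By (\ref{eq:end}), the gap produced at $p$ by the other necks must equal $hs_p$:
\begin{equation}\label{eq:match}
hs_p=-\sum_{p'\ne p}(\alpha_p\cdot\alpha_{p'})\,q_{p'}G(p,p').
\end{equation}
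This says that $q$ is a critical point of
$$\Phi_P(q)=\frac{14h}{15}\sum_pq_p^{15/14}+\frac12\sum_{p\ne p'}(\alpha_p\cdot\alpha_{p'})\,q_pq_{p'}G(p,p').$$

\begin{lem}\label{lem:q}
Let $\delta$ be small, $k$ large and $P\in\cC$. In a fixed small $\ell^\infty$-ball around $(1,\dots,1)$, the Hessian of $\Phi_P$ has a uniformly bounded inverse on $\ell^\infty$, and $\Phi_P$ has a unique critical point $q$. This point depends smoothly on $P$, and $\max_p|q_p-1|\to0$ along equidistributed sequences.
\end{lem}

\begin{proof}
For small fixed $\rho$ let $G_\rho=(G^r)^r$, with $r=\rho/\tau$. On the unit sphere, $KG_\rho$ is a fixed continuous kernel. By (\ref{eq:mean}) and (\ref{eq:sums}),
\begin{equation}\label{eq:Grho}
\sum_{p'\ne p}|G-G_\rho|(p,p')\lesssim R^{-12}+\rho .
\end{equation}
Along an equidistributed sequence, the gradient of $\Phi_P$ at $(1,\dots,1)$ therefore tends to $0$ in $\ell^\infty$.

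Suppose that along such a sequence there are unit vectors $y\in\ell^\infty$ whose images under the Hessian at $(1,\dots,1)$ tend to $0$. By (\ref{eq:Grho}), on each $P_i$ the vector $y$ is approximated uniformly, to any given accuracy, by equicontinuous functions on the unit sphere. A subsequence converges to a non-zero pair of continuous functions that is annihilated by the limit operator. On spherical harmonics of degree $j$, this operator has the eigenvalues
$$h\Big(\frac1{14}+\frac{30\lambda}{j(j+14)-30}\Big),\qquad\lambda\in\{1,3\},$$
and none of them is zero. This contradiction bounds the inverse at $(1,\dots,1)$ when $\delta$ is small. The non-quadratic part of $\Phi_P$ is diagonal, so the remaining assertions follow from the inverse function theorem in $\ell^\infty$.
\end{proof}

From now on $q$ is this critical point and $\Phi(P)=\Phi_P(q)$. By (\ref{eq:match}),
\begin{equation}\label{eq:Euler}
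\Phi(P)=\frac{13h}{30}\sum_ps_p^{15}.
\end{equation}
We define the potentials and the gaps
$$\psi_i=\sum_{p\in P_i}q_pG(\cdot,p),\qquad g_1=-2\psi_1+\psi_2,\qquad g_2=\psi_1-2\psi_2 .$$

\begin{oss}\label{oss:unif}
By (\ref{eq:sums}), along an equidistributed sequence the sum $\psi_i(x)$, with the term of the point nearest to $x$ omitted, tends to $-h$ uniformly in $x$. In particular $g_i\to h$ at points whose distance from $P$ tends to infinity. For general $P\in\cC$ the same statements hold up to an error that is small with $\delta$.
\end{oss}

\section{Gluing the necks}\label{sec:glue}

No symmetry is assumed in this section. For $P\in\cC$ we use the weights
$$\omega(x)=\tau^2+\sum_p\jb{x-p}^{-16},\qquad\sigma(x)=\tau+\sum_p\jb{x-p}^{-14}.$$
By (\ref{eq:sums}),
\begin{equation}\label{eq:pot}
\int_\Sigma\frac{\omega(y)\,dy}{|x-y|^{13}}\lesssim1,\qquad\int_\Sigma\frac{\omega(y)\,dy}{|x-y|^{14}}\lesssim\sigma(x).
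\end{equation}
We also have
\begin{equation}\label{eq:cubic}
\tau^3+\tau^2\sigma+\sigma^3\lesssim\big(\eps+\jb{\dist(x,P)}^{-26}\big)\,\omega .
\end{equation}
The first two terms are bounded using (\ref{eq:sums}). For the third, the points at distance more than $R^{-12}/\tau$ from $x$ contribute $O(\tau R)$ to $\sigma$. For the other points we use (\ref{eq:sums}) and H\"older's inequality $(\sum t_p^{14})^3\le(\sum t_p^{16})(\sum t_p^{13})^2$, with $t_p=\jb{x-p}^{-1}$.

\subsection{The approximate solution}

\textit{Definition of $S_P$.} Let $R'=R^{2/3}$, and write $r=|x-p|$. Choose a smooth radial function $f_p$ on $\Sigma$, depending smoothly on $s_p$, such that
$$f_p=F_{s_p}(r)-hs_p/2\ \text{ for }2\le r\le R'/2,\qquad f_p=-q_pG(\cdot,p)\ \text{ for }r\ge R'.$$
We interpolate by a standard cutoff on $R'/2\le r\le R'$, and we extend to $r\le2$ with bounded derivatives. Put $u=(u_1,u_2,u_3)=\sum_pf_p\alpha_p$.

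Let $p\in P_i$. By (\ref{eq:match}) and (\ref{eq:sums}), on $3\le r\le4$ the functions $u_{i+1}$ and $u_i$ are $O(\eps)$-close, with derivatives, to $z_p\pm F_{s_p}(r)$ for some constant $z_p$. Over $r\le3$ we replace these two graphs by that catenoid, in normal coordinates at $p$, and we interpolate over $3\le r\le4$. The remaining sheet is not changed.

Doing this at every $p$ produces a closed connected hypersurface $S_P$. It is embedded and lies in $\{|z|<1\}$, by Remark \ref{oss:unif}. Let $\Omega_P$ be the component of $\{|z|<2\}\setminus S_P$ that contains $\{-2<z<-1\}$. Let $\nu$ be its outward normal and $H=\operatorname{div}\nu$.

\textit{Norms.} We write $|\cdot|_{j,\mu}(x)$ for the $C^{j,\mu}$ norm on the unit ball around $x$, with $\mu=1/2$. For functions on $S_P$ put
$$\|w\|=\sup|w|+\sup\frac{|\nabla w|_{1,\mu}}{\sigma},\qquad\|f\|_*=\sup\frac{|f|_{0,\mu}}{\omega}.$$

\begin{lem}\label{lem:error}
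$\|H_{S_P}\|_*\lesssim\eps$.
\end{lem}

\begin{proof}
Over $r\le4$ this is clear from the construction. Over $4\le r\le R'/2$, the function $u-f_p\alpha_p$ is annihilated by $\cL$ and its derivatives are $O(\eps)$. Comparing with the equation of the Euclidean catenoid, the mean curvature of the two joined sheets is $O(\eps r^{-28}+\tau^2r^{-13}+\tau^3)$. That of the remaining sheet is $O(\eps^3)$. Both are $O(\eps r^{-16})$.

At distance at least $R'/2$ from $P$, we have $\cQ(u_j)=O(\eps\omega)$ by (\ref{eq:cubic}). There $\cL u$ vanishes, except over the annuli $R'/2\le r\le R'$, where it is $O(r^{-43}+\tau^2r^{-13})=O(\eps r^{-16})$. The H\"older norms obey the same bounds.
\end{proof}

\subsection{Solving up to a force at each neck}

Choose a unit vector field $Y$ along $S_P$, uniformly transverse to it. We take $Y=\partial_z$ except on the catenoidal pieces over $r\le3$, where $Y$ is rotationally symmetric. Let $S_{P,w}$ be the hypersurface obtained by moving each point by $wY$, in the coordinates used above, and let $\Omega_{P,w}$ be the corresponding region. Let $J$ be the linearization of $w\mapsto H_{S_{P,w}}$ at $0$.

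Fix a cutoff $\chi\ge0$ that equals $1$ on $[0,3/2]$ and vanishes on $[2,\infty)$. Define the $T_p\Sigma$-valued quantities
$$X_p(x,z)=\chi(|x-p|)\exp_p^{-1}x,\qquad I_p(w)=\int_{\Omega_{P,w}}X_p\,d\mathrm{vol}.$$
By rotational symmetry of the neck, $I_p(0)=O(\eps)$. We will solve, for $w$ and for vectors $c_p\in T_p\Sigma$,
\begin{equation}\label{eq:LS}
H_{S_{P,w}}=\sum_pc_p\cdot X_p,\qquad I_p(w)=0\quad\text{for all }p\in P.
\end{equation}
On the Euclidean catenoid the radial component of the normal has a sign, so
\begin{equation}\label{eq:pair}
\int\chi\,x_l\,\nu_{l'}=\kappa\,\delta_{ll'}\qquad\text{with }\kappa\ne0 .
\end{equation}

\begin{lem}\label{lem:lin}
For $\delta$ small and $k$ large, the map $(w,c)\mapsto\big(Jw-\sum c_p\cdot X_p,\ (I_p'(0)w)_p\big)$ is an isomorphism, and
$$\|w\|+\max_p|c_p|\lesssim\Big\|Jw-\sum c_p\cdot X_p\Big\|_*+\max_p|I'_p(0)w| .$$
\end{lem}

\begin{proof}
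The map is Fredholm of index $0$, so it suffices to prove the estimate. If it fails, there is an equidistributed sequence along which the left side equals $1$ and the right side tends to $0$.

\textit{Step 1: near the necks.} Around any sequence of points $p\in P$, the hypersurfaces converge to the union of the unit catenoid and a horizontal plane. A subsequence of $(w,c_p)$ converges to a bounded solution of the limit problem. Test the limit equation on the catenoid with $\nu_l$. The boundary terms vanish at infinity, so (\ref{eq:pair}) gives $c_p\to0$. The limit of $w$ is then constant on the plane, and it defines a bounded Jacobi field on the catenoid. The constraint and (\ref{eq:pair}) exclude horizontal translations.

By Section \ref{sec:cat} there are therefore bounded vectors $a_p\in\R^3$ with the following property. On balls of fixed radius, uniformly in $p$, the function $w$ is $o(1)$-close in $C^{2,\mu}$ to the combination of vertical translations and a dilation that moves the three ends by $a_p$. By (\ref{eq:end}), the vertical displacement of the ends under this variation is
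$$a_p-y_p\alpha_p\,\frac{r^{-13}}{13}+O(r^{-41}),\qquad\text{where }y_p=\frac{14}{h}\,\alpha_p\cdot a_p .$$

\textit{Step 2: the vectors $a_p$ tend to $0$.} Let $\zeta$ be a cutoff on $\Sigma$ that vanishes within distance $4$ of $P$ and equals $1$ beyond distance $5$. We regard $\tilde w=\zeta w$ as an $\R^3$-valued function on $\Sigma$. Then $|\cL\tilde w|\lesssim\omega$. Fix a large $L$. By (\ref{eq:cubic}),
\begin{equation}\label{eq:outer}
|\cL\tilde w|_{0,\mu}\le(CL^{-26}+o(1))\,\omega
\end{equation}
at distance at least $L$ from $P$. By Step 1 and the divergence theorem,
$$\int_{B_L(p)}\cL\tilde w=\varsigma y_p\alpha_p+O(L^{-28})+o(1).$$
Evaluate Green's formula for $\tilde w$ at a point at distance $2L$ from $p$, using (\ref{eq:sums}) and (\ref{eq:pot}). Since $L$ is arbitrary, we obtain
$$a_p=-\sum_{p'\ne p}y_{p'}\alpha_{p'}G(p,p')+o(1),$$
uniformly in $p$. The scalar product of this identity with $\alpha_p$ says that the Hessian of $\Phi_P$ maps $y$ to $o(1)$. By Lemma \ref{lem:q} we get $y\to0$, and hence $a_p\to0$ uniformly.

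\textit{Step 3: conclusion.} Now $w\to0$ on balls of fixed radius around $P$, so (\ref{eq:outer}) holds on all of $\Sigma$. Green's formula, (\ref{eq:pot}) and the Schauder estimates give $\|w\|\le CL^{-26}+o(1)$. This is a contradiction for large $L$.
\end{proof}

By the structure of $\cQ$ and by (\ref{eq:cubic}), the nonlinear remainder in (\ref{eq:LS}) has Lipschitz constant $O(t)$ on the ball of radius $t$, for the norms of Lemma \ref{lem:lin}. The contraction principle and Lemma \ref{lem:error} give a solution of (\ref{eq:LS}) with
\begin{equation}\label{eq:w}
\|w\|+\max_p|c_p|\lesssim\eps,\qquad|\cL(\zeta w)|\lesssim\eps\omega .
\end{equation}
It is unique in a fixed small ball. Hence it depends smoothly on $P$ and is equivariant under the isometries of $\Sigma$. We denote the resulting smooth embedded hypersurface by $\widehat S_P$, and its area by $E(P)$.

\subsection{The variation of the area}

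\begin{lem}\label{lem:force}
Let one point $p\in P$ move along a Killing field $\xi$ of $\Sigma$ with $|\xi|\le1$, while the other points stay fixed. Put $\sigma_p=\tau+\sum_{p'\ne p}|p-p'|^{-14}$. Then the derivatives of $E$ and $\Phi$ satisfy
\begin{equation}\label{eq:dE}
\dot E=c_p\cdot\int_{\widehat S_P}X_p\,\langle\xi,\nu\rangle,\qquad|\dot E+\varsigma\dot\Phi|\lesssim\eps\,\sigma_p .
\end{equation}
\end{lem}

\begin{proof}
Let $v$ be the normal velocity of $\widehat S_P$. Differentiating the constraints gives $\int X_{p'}v=0$ for $p'\ne p$. Rotating back by the flow of $\xi$ before differentiating gives $\int X_p(v-\langle\xi,\nu\rangle)=0$. Since $\dot E=\int Hv$, the first formula follows.

Let $B=B_r(p)$ with $r=\frac12\sigma_p^{-1/14}$. Then $r\ge cR$, and every other point of $P$ is at distance at least $2r$ from $p$. By the first formula, $\dot E$ is the integral of $H\langle\xi,\nu\rangle$ over the part of $\widehat S_P$ above $B$. As $\xi$ is a Killing field of the warped product, this is minus the flux of $\xi$ through the boundary of that part.

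Near $\partial B$ the three sheets are the graphs of the components of $\tilde u=u+\zeta w$, and $|\nabla\tilde u|\lesssim\sigma_p$ there. The area integrand of each graph is
$$1+\tfrac12|\nabla\tilde u_j|^2-15\tau^2\tilde u_j^2+O(\tau^3+\tau^2|\nabla\tilde u_j|^2+|\nabla\tilde u_j|^4).$$
Let $\eta$ be the outward normal of $B$. Since $\int_{\partial B}\xi\cdot\eta=0$, we find
$$\dot E=\int_{\partial B}\Big[\xi\tilde u\cdot\partial_\eta\tilde u-\big(\tfrac12|\nabla\tilde u|^2-15\tau^2|\tilde u|^2\big)\,\xi\cdot\eta\Big]+O\big(r^{14}(\tau^3+\tau^2\sigma_p^2+\sigma_p^4)\big).$$
The error is $O(\eps\sigma_p)$, because $\tau\le\sigma_p\lesssim\eps$. By the divergence theorem, the integral equals $\int_B\cL\tilde u\cdot\xi\tilde u$.

We now write $\tilde u$ by Green's formula. The sources inside $B$ contribute nothing to the last integral, because $G$ is symmetric and $(\xi_x+\xi_y)G(x,y)=0$. The sources outside $B$ produce, in $B$, the sum of
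$$v^0=-\sum_{p'\ne p}q_{p'}\alpha_{p'}G(\cdot,p')\qquad\text{and}\qquad v^1=-\varsigma^{-1}\int_{\Sigma\setminus B}G(\cdot,y)\,\cL(\zeta w)(y)\,dy .$$
In $B$ we have $|\nabla v^0|\lesssim\sigma_p$ and, by (\ref{eq:w}), $|\nabla v^1|\lesssim\eps(\sigma_p+r^{-15})\lesssim\eps\sigma_p$. Moreover $\cL\tilde u=\alpha_p\cL f_p+O(\eps\omega)$ in $B$, with $\int_B|\cL f_p|\lesssim1$ and $\int_B\omega\lesssim1$. Therefore
$$\dot E=\int_B\cL f_p\;\alpha_p\cdot\xi v^0+O(\eps\sigma_p)=\varsigma q_p\,\alpha_p\cdot\xi v^0(p)+O(\eps\sigma_p).$$
The last step is Green's identity, using $\cL(\xi v^0)=0$ in $B$ and $f_p=-q_pG(\cdot,p)$ near $\partial B$. Since $q$ is critical for $\Phi_P$, the main term is $-\varsigma\dot\Phi$.
\end{proof}

\section{Positions of the necks (choice of $P$)}\label{sec:pos}

\subsection{Symmetric configurations}

Consider the group generated by multiplying one coordinate of $\mathbb C^8$ by $e^{2\pi i/k}$ and by conjugating one coordinate. Let $\Lambda_1$ be the set of points of $\Sigma$ whose coordinates are all non-zero, with arguments in $\frac{2\pi}k\mathbb Z$. Let $\Lambda_2=e^{i\pi/k}\Lambda_1$. The orbit of a point $p\in\Lambda_i$ has $k^8$ elements, and its stabilizer fixes exactly the subspace $T_p\Lambda_i$ of $T_p\Sigma$. Every point of $\Sigma$ has a coordinate of modulus at least $1/(\sqrt8\,\tau)$, so
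\begin{equation}\label{eq:apart}
\dist(\Lambda_1,\Lambda_2)\ge cd .
\end{equation}
A configuration is \textit{symmetric} if each $P_i$ is a union of $k^7$ orbits in $\Lambda_i$. In that case $q$ is invariant under the group, by uniqueness. For $e\in\R^2$, we write $q+e$ for the vector obtained by adding $e_i$ to the entries of $q$ on $P_i$.

\begin{lem}\label{lem:saddle}
Let $\delta$ be small and $k$ large, and let $P\in\cC$ be symmetric.
\begin{description}
\item[(a)] For small $e\in\R^2$ we have $\Phi_P(q+e)\le\Phi(P)-cK|e|^2$. If $\tilde q$ is invariant, close to $q$ in $\ell^\infty$, and has the same sum as $q$ over each $P_i$, then $\Phi_P(\tilde q)\ge\Phi(P)$.
\item[(b)] A sequence of such configurations with $\limsup\Phi(P)/K\le13h/15$ is equidistributed.
\end{description}
\end{lem}

\begin{proof}
(a) In the directions $e$, the Hessian of $\Phi_P$ divided by $K$ is close to a matrix with eigenvalues $h(\frac1{14}-1)$ and $h(\frac1{14}-3)$. This gives the first inequality.

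Let $y$ be invariant, with zero sum over each $P_i$. The measures $\sum_{P_i}y_p\delta_p$ have no components of degree $0$ or $1$, and the kernel $G_\rho$ is non-negative on harmonics of degree at least $2$. By (\ref{eq:Grho}), with $\rho$ small, the Hessian is positive on $y$. This gives the second inequality.

(b) Choose $e$ so that $\tilde q=q+e$ has sum $K$ over each $P_i$. Then $\Phi_P(\tilde q)\le\Phi(P)$ by (a). Along a subsequence, the measures $K^{-1}\sum_{P_i}\tilde q_p\delta_p$ converge on the unit sphere to probability measures with no component of degree $1$. By (\ref{eq:Grho}), the double sum in $\Phi_P(\tilde q)/K$ converges to the corresponding double integral. That integral is at least $-h$, with equality only if both limit measures are uniform. By Jensen's inequality, the first sum in $\Phi_P(\tilde q)/K$ is at least $28h/15$, with asymptotic equality only if $\tilde q\to1$ in mean square. The assumption forces both equalities, and the claim follows.
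\end{proof}

We will maximize the area over symmetric configurations that satisfy
\begin{equation}\label{eq:count}
\#(P\cap B_r(x))\le m(r)\qquad\text{for all }x\in\Sigma,\ r\ge R .
\end{equation}
Since $m(R)<2$, this condition keeps the points at mutual distance at least $2R$.

\textit{A reference configuration.} Map $\Sigma$ to the positive part of $\Sp^7$ by $x\mapsto\tau(|x_1|,\dots,|x_8|)$, and let $\mathfrak m$ be the image of the uniform probability measure. Divide the image into cells comparable to cubes of side $R^9/k$, and discard those within $1/R$ of the boundary. In each remaining cell $Z$ choose $(1+o(1))k^7\mathfrak m(Z)$ points, so that there are $k^7$ points in total, at mutual distance at least $c/k$. Let $P^0_i$ be the union of the corresponding orbits in $\Lambda_i$.

This sequence of configurations is equidistributed, and its points are $cd/R$-separated. A ball of radius $r$ contains at most $C\tau^2(r+R^9d)^{15}$ of them, with an absolute constant $C$. So (\ref{eq:count}) holds if $A$ is large. By Lemma \ref{lem:q} and (\ref{eq:Euler}), $\Phi(P^0)/K\to13h/15$.

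\textit{Definition of $\cA$.} Choose $\vartheta_k\to0$ such that $\vartheta_k\ge1/R$ and $P^0$ satisfies
\begin{equation}\label{eq:level}
\Phi(P)\le(13h/15+\vartheta_k)K .
\end{equation}
Let $\cA$ be the set of symmetric $P\in\cC$ that satisfy (\ref{eq:count}) and (\ref{eq:level}). It is non-empty and compact. By Lemma \ref{lem:saddle} (b), every sequence taken from these sets is equidistributed.

\subsection{Moving one orbit}

Let $P\in\cA$ and $p\in P_i$, and let $O$ be the orbit of $p$. The set $O$ is $2R$-separated and lies on an $8$-dimensional torus, so
\begin{equation}\label{eq:own}
\sum_{p'\in O}(r+|p-p'|)^{-13}\lesssim R^{-8}r^{-5}\qquad\text{for }r\ge R .
\end{equation}
When the whole orbit moves, its interaction with itself is counted once and not twice. We therefore put
$$\psi_i^*(p)=\sum_{p'\in P_i\setminus O}q_{p'}G(p,p')+\frac12\sum_{p'\in O\setminus\{p\}}q_{p'}G(p,p'),\qquad g_i^*(p)=-2\psi_i^*(p)+\psi_{3-i}(p).$$
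By (\ref{eq:match}) and (\ref{eq:own}), $g_i^*(p)=hs_p+O(R^{-13})$.

Call $y\in\Lambda_i$ \textit{free} if all its coordinates have modulus at least $\tau^{-99/100}$ and
\begin{equation}\label{eq:free}
\#(P\cap B_{2r}(y))\le m(r)/2\qquad\text{for all }r\ge R .
\end{equation}

\begin{lem}\label{lem:move}
Let $P$ maximize $E$ on $\cA$. Then $g_i(y)\le g_i^*(p)+C\eps$ for every $p\in P_i$ and every free $y\in\Lambda_i$.
\end{lem}

\begin{proof}
Let $O'$ be the orbit of $y$, and let $P'$ be obtained from $P$ by replacing $O$ with $O'$. The points of $O'$ are $c\tau^{1/100}d$-separated, so a ball of radius $r\ge R$ contains at most $\max\{1,m(r)/2\}$ of them. By (\ref{eq:free}), the set $P\cup O'$ satisfies (\ref{eq:count}). In particular $P'\in\cC$.

\textit{Change of $\Phi$.} Transfer $q$ to $P'$ by giving the value $q_p$ to the points of $O'$. Only the terms involving $O$ and $O'$ change. The self-interaction of $O'$ is $o(\eps)$ per point, and $\sum_{p'\in O}G(y,p')\ge-Ck^{-7}$. Hence
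$$\Phi_{P'}(q)-\Phi_P(q)\le k^8q_p\big(g_i^*(p)-g_i(y)+o(\eps)\big).$$
Replacing $q$ by $q+e$ changes the left side by $O(k^8|e|)$. Choose $e$ so that $q+e$ has the same two sums as the critical point for $P'$. Lemma \ref{lem:saddle} (a) gives $\Phi(P')\le\Phi_{P'}(q+e)$ and $\Phi_P(q+e)\le\Phi(P)-cK|e|^2$. Since $Ck^8|e|-cK|e|^2\lesssim k^8\cdot k^{-7}$, we obtain
\begin{equation}\label{eq:dPhi}
\Phi(P')-\Phi(P)\le k^8q_p\big(g_i^*(p)-g_i(y)+\eps\big).
\end{equation}

\textit{Change of $E$.} We pass from $P$ to $P'$ by moving the $k^8$ points one at a time, through configurations that are not symmetric. To move a point from $x_0\in O$ to $x_1\in O'$, we follow the minimizing geodesics from $x_0$ to a uniformly random point of $\Sigma$, and from there to $x_1$.

The probability that this path comes within $R/b$ of one of the other points $p'$ is at most
$$C(R/b)^{14}\sum_{p'}\big(|x_0-p'|^{-14}+|x_1-p'|^{-14}\big)\le Cb^{-14}.$$
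The constants here are absolute, because $P\cup O'$ satisfies (\ref{eq:count}). We fix $b$ so that this probability is less than $1/2$.

The expected length measure of the path has density $\lesssim|x-x_0|^{-14}+|x-x_1|^{-14}$. So the expected integral along the path of the weight in Lemma \ref{lem:force} is
$$\lesssim1+\sum_{p'}\big(|x_0-p'|^{-13}+|x_1-p'|^{-13}\big)\lesssim1 .$$
Hence there is a path along which the configuration stays in $\cC$ and this integral is $O(1)$. Integrating (\ref{eq:dE}) along such paths gives
$$\big|E(P')-E(P)+\varsigma\big(\Phi(P')-\Phi(P)\big)\big|\lesssim k^8\eps .$$

If $g_i(y)-g_i^*(p)$ exceeded a large multiple of $\eps$, then (\ref{eq:dPhi}) would give $P'\in\cA$ and $E(P')>E(P)$. This is impossible.
\end{proof}

\subsection{The constraints are not active}

\begin{Prop}\label{Prop:interior}
For large $k$, a maximizer $P$ of $E$ on $\cA$ is an interior point of $\cA$ in the space of symmetric configurations.
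\end{Prop}

\begin{proof}
Let $M_i=\min_{P_i}g_i^*$, and define $l_1,l_2$ by $M_i=-2l_i+l_{3-i}$. Put $\varphi_i=\psi_i-l_i$ and $\varphi_i^*=\psi_i^*-l_i$. The definition of $M_i$ and Lemma \ref{lem:move} give
\begin{align}
2\varphi_i^*&\le\varphi_{3-i}&&\text{on }P_i,\label{eq:up}\\
2\varphi_i&\ge\varphi_{3-i}-C\eps&&\text{at the free points of }\Lambda_i.\label{eq:low}
\end{align}
Set
$$N_i=\max\{0,\max_{P_i}\varphi_i^*\},\qquad L_i=\max\{0,-\inf_\Sigma\varphi_i\},\qquad\Theta=\eps+\max\{N_1,N_2,L_1,L_2\}.$$
By Remark \ref{oss:unif} we have $M_i\to h$, $l_i\to-h$ and $\Theta\to0$. We will show that $\Theta\lesssim\eps$.

\textit{Step 1: counting points.} Let $p\in P_i$ and $R^3\le D\le c/\tau$. By (\ref{eq:mean}) and (\ref{eq:own}),
\begin{equation}\label{eq:atneck}
\psi_i^*(p)-\psi_i^D(p)\ge\frac12\sum_{p'\in P_i\setminus\{p\}}q_{p'}(G-G^D)(p,p')-\eps\ge-\eps .
\end{equation}
The left side is at most $N_i+L_i+C\tau^2D^2$. Taking $D=\max\{4r,R^3\}$ bounds the number of other points of $P_i$ in $B_{2r}(p)$. For $r\ge c/\tau$ we use $\#P=2K$ instead. Together with (\ref{eq:apart}), this gives
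\begin{equation}\label{eq:better}
\#(P\cap B_r(x))\le1+C_0\big(\Theta r^{13}+\tau^2r^{15}\big)\qquad\text{for all }x\text{ and }r .
\end{equation}
The constant $C_0$ is absolute, and in particular independent of $A$. We fix $A$ large compared with $C_0$.

\textit{Step 2: the bound on $N_i$.} Write $\varphi_i^D=\psi_i^D-l_i$, and let $T(D)=\max_\Sigma\varphi_i^D$. This is non-increasing in $D$. We use the radii $D_j=R^{3+j}$ for $0\le j\le j_0=\lfloor\sqrt R\rfloor$, all of which are $o(d)$.

For such radii $\psi_i^D=-h+o(1)$. So $\Delta\psi_i^D=-30\tau^2\psi_i^D>0$ at distance more than $D$ from $P_i$, and every maximum point $x$ of $\varphi_i^D$ lies within $D$ of some $p\in P_i$. Since $\varphi_i+L_i\ge0$ and $B_D(x)\subset B_{2D}(p)$, inequality (\ref{eq:atneck}) yields $|\varphi_i^D|\lesssim\Theta$ on all of $\Sigma$. By the pigeonhole principle there is $j\geq1$ with
$$T(D_{j-1})-T(D_j)\lesssim\Theta/j_0=o(\Theta).$$

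Let $x$ be a maximum point of $\varphi_i^{D_j}$, and let $p\in P_i$ satisfy $|x-p|\le D_j$. Consider
$$v=\big(T(D_{j-1})-\varphi_i^{D_{j-1}}\big)/\Theta$$
in coordinates centred at $x$ and rescaled by $D_j$. Then $0\le v\le C$ and $\Delta v\ge-o(1)$. The mean of $\varphi_i^{D_{j-1}}$ over $B_{D_j}(x)$ is $\varphi_i^{D_j}(x)+o(\Theta)$, since the two averaging kernels differ essentially only on a boundary layer of relative volume $O(1/R)$. So $v$ has mean $o(1)$ on the unit ball.

Every $L^1_{\rm loc}$ limit $v_\infty$ is thus a bounded non-negative subharmonic function that vanishes on the unit ball. The limit $p_\infty$ of $p$ lies in the closure of that ball. For small $t$ the mean value inequality gives $\sup_{B_t(p_\infty)}v_\infty\le(1-c)\sup_{B_{3t}(p_\infty)}v_\infty$, so these suprema tend to $0$ with $t$. The mean value inequality for $v$ then gives $v(p)\to0$. By (\ref{eq:atneck}),
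$$T(D_{j_0})\le T(D_{j-1})\le N_i+\eps+o(\Theta).$$
By (\ref{eq:apart}) we have $\varphi_i=\varphi_i^{D_{j_0}}$ on $P_{3-i}$. So (\ref{eq:up}) gives $2N_{3-i}\le N_i+\eps+o(\Theta)$ for $i=1,2$, and therefore
\begin{equation}\label{eq:N}
\max\{N_1,N_2\}\le\eps+o(\Theta).
\end{equation}

\textit{Step 3: most points are free.} Let $\pi_i:\Sigma\to\Lambda_i$ be the map, defined almost everywhere, that rounds the argument of each coordinate to the nearest allowed value. Then
\begin{equation}\label{eq:proj}
|\pi_i(x)-x|\lesssim d,\qquad\mathrm{vol}\,\pi_i^{-1}(B_r(y))\lesssim r^7(r+d)^8 .
\end{equation}
Fix a small $\theta>0$ and a point $x_0\in\Sigma$. Put $\rho=\theta\sqrt\Theta/\tau$, and let $Z$ be the set of $x\in B_\rho(x_0)$ such that $\pi_i(x)$ is free. We claim that $Z$ fills a fraction $1-o(1)$ of this ball.

The condition on the moduli excludes a fraction $o(1)$, because $\tau\rho\ge\theta R^{-7}$. If (\ref{eq:free}) fails at a point $y$ for some radius $r$, then (\ref{eq:better}) and the choice of $A$ imply $r\lesssim\Theta/\tau=o(\rho)$. For such $r\ge R$ we have $r^7(r+d)^8\lesssim\Theta\tau^{-2}m(r)$. By Vitali's covering lemma and (\ref{eq:proj}), the volume excluded by (\ref{eq:free}) is
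$$\lesssim\Theta\tau^{-2}\,\#(P\cap B_{2\rho}(x_0))\lesssim\Theta\,\theta^{-2}\rho^{15},$$
where we used (\ref{eq:better}) again. This proves the claim.

\textit{Step 4: the bound on $L_i$.} We have
$$\rho^{-15}\int_Z|\psi_i(\pi_i(x))-\psi_i(x)|\,dx\lesssim\frac d\rho+\frac{d^8}{\rho^2}=o(\eps).$$
The first term comes from the gradient bound on $G$, applied to the points of $P_i$ at distance more than $Cd$ from $x$. The second comes from the nearer points. There are $O(\rho^{13})$ points of $P$ in $B_{2\rho}(x_0)$, and each contributes $O(d^8)$ to the integral, by (\ref{eq:proj}) and because free points are at distance at least $2R$ from $P$.

On $Z$ we now use (\ref{eq:low}) and $\varphi_{3-i}\ge-L_{3-i}$. On the rest of the ball we use $\varphi_i\ge-L_i$. The mean of $\varphi_i$ over $B_\rho(x_0)$ is then at least $-\frac12L_{3-i}-C\eps-o(\Theta)$. Since $\psi_i\ge\psi_i^\rho$, the value $\varphi_i(x_0)$ is at least this mean minus $C\tau^2\rho^2=C\theta^2\Theta$. As $x_0$ is arbitrary, for small $\theta$ we get
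$$2L_i\le L_{3-i}+C\eps+\Theta/2\qquad(i=1,2).$$
So $\max\{L_1,L_2\}\le C\eps+\Theta/2$. Together with (\ref{eq:N}), this proves that $\Theta\lesssim\eps$.

\textit{Step 5: conclusion.} We have $\Theta\lesssim R^{-14}=o(R^{-13})$. By (\ref{eq:better}) and the choice of $A$, it follows that $\#(P\cap B_{2r}(x))\le m(r)$ for all $r\ge R$. (If the second summand in (\ref{eq:better}) is less than $1$, then the count is at most $1$.) So (\ref{eq:count}) is preserved by small displacements of $P$.

Next, Steps 2 and 4 give $\psi_i^{D_{j_0}}=l_i+O(\eps)$ on $\Sigma$. With (\ref{eq:atneck}) this gives $g_i^*=M_i+O(\eps)$ on $P_i$, and so $hs_p=M_i+O(R^{-13})$ there. Taking the mean of $\psi_i^{D_{j_0}}$ over $\Sigma$, we find $l_i=-h(M_i/h)^{14}+O(R^{-13})$. The numbers $x_i=M_i/h$ tend to $1$ and therefore satisfy
$$x_i=2x_i^{14}-x_{3-i}^{14}+O(R^{-13}).$$
The linearization of this system at $(1,1)$ is invertible, so $x_i=1+O(R^{-13})$. By (\ref{eq:Euler}) and $\vartheta_k\ge1/R$, inequality (\ref{eq:level}) is strict. The conditions that define $\cC$ also persist under small displacements, by (\ref{eq:count}) and equidistribution.
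\end{proof}

\section{Conclusion of the proof of Theorems \ref{thm:triple}, \ref{thm:cone} and \ref{thm:peak}}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:triple}]
Let $P$ maximize $E$ on $\cA$, and let $S=\widehat S_P$. By equivariance, for $p\in P_i$ the vector $c_p$ is fixed by the stabilizer of $p$, so it is tangent to $\Lambda_i$. Move the orbit of $p$ symmetrically, giving $p$ the velocity $c_p$. The derivative of $E$ vanishes by Proposition \ref{Prop:interior}. By (\ref{eq:dE}), (\ref{eq:pair}) and (\ref{eq:w}), it equals $k^8(\pm\kappa+o(1))|c_p|^2$. So every $c_p$ vanishes and $S$ is minimal.

Fix a large $L$. Over each ball $B_{2L}(p)$, uniformly in $p$, the hypersurface $S$ converges in $C^2$ to the union of the unit catenoid and a plane. At distance at least $L$ from $P$ we have $|A|^2+|\mathrm{Ric}|\le CL^{-28}+o(1)$. Localize the second variation by a quadratic partition of unity adapted to these regions. By (\ref{eq:cateig}), the first eigenvalue is at least $-14-CL^{-2}-o(1)$, which exceeds $-15$.

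Finally, take two balls of radius $R/10$ with disjoint closures in an annulus $B_R(p)\setminus B_{R/2}(p)$, where $p\in P$. By Remark \ref{oss:unif} and (\ref{eq:w}), over these balls $S$ consists of three graphs with gradients $o(1)$ and gaps $h+o(1)$. Scaling back by $\tau$ gives (i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
We use the notation of Section \ref{sec:red}. Since $na\to\infty$ and $\tau_{k+1}/\tau_k\to1$, we can choose $k=k(n)\to\infty$ such that
$$na\tau\to8 .$$
Apply Theorem \ref{thm:triple} with $\beta=\beta_n$, and let $\Gamma\subset\Sp^n$ be the lift of $S$. It is a smooth closed connected embedded minimal hypersurface. On $\{|z|<2\tau\}$ we have $W=1+O(\tau)$. So lengths in the quotient of $\Sp^n$ are $(1+o(1))a$ times the lengths in the warped product.

\textit{Stability.} The first eigenfunction of the Jacobi operator of $\Gamma$ is $O(n-15)$-invariant. On invariant variations, the second variation of $\Gamma$ is a constant multiple of that of $S$. By (i), the first eigenvalue of $-\Delta_\Gamma-|A_\Gamma|^2$ is therefore at least
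$$-\frac{15+o(1)}{(a\tau)^2}=-\Big(\frac{15}{64}+o(1)\Big)n^2>-\frac{(n-2)^2}{4}.$$
So the cone $\Co$ over $\Gamma$ is strictly stable.

\textit{Cancelling two sheets.} Let $U$ be one of the balls in (ii), and let $\mathfrak a$ be the area of the part of the Clifford hypersurface above $U$. Let $D\subset\Sp^n$ be the lift of the region over $U$ between two consecutive sheets. Its volume is $(h+o(1))a\tau\mathfrak a$. Its boundary consists of two pieces of $\Gamma$, each of area $(1+o(1))\mathfrak a$, and a lateral wall of area $O(\tau/\varrho)\mathfrak a=o(\mathfrak a)$.

The set $\widehat D=\{tx:x\in D,\ 0<t<1\}$ lies in one component $V$ of $\R^{n+1}\setminus\Co$. Removing it from $V$ deletes the cones over the two pieces of $\Gamma$. It adds the cone over the wall and the cap $D$. The perimeter changes by
\begin{equation}\label{eq:gain}
-\frac{(2+o(1))\mathfrak a}{n}+(h+o(1))a\tau\mathfrak a=\frac{\mathfrak a}{n}\big(8h-2+o(1)\big),
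\end{equation}
which is negative by (\ref{eq:h}). The layers below and above the middle sheet lie on opposite sides of $\Gamma$. So $\Co$ minimizes on neither side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:peak}]
Fix a small $\lambda_0>0$. By Allard's theorem, after a suitable rescaling at the given point, $\partial\Omega$ is as close as we wish to $\Co$ in $C^1$ on the annulus $\{\lambda_0/2<|x|<2\}$. Over $U_1$ choose the thin layer that lies in $\Omega$. Over $U_2$ choose the one that lies outside $\Omega$.

For $\lambda\in[\lambda_0,1]$, let $D^-_\lambda\subset\Omega$ and $D^+_\lambda\subset\Omega^c$ be the corresponding regions between sheets of $\partial\Omega$, intersected with $\{\lambda_0<|x|<\lambda\}$. The closures of $D_1^-$ and $D_1^+$ are disjoint. On the cone, by (\ref{eq:gain}), removing the first region or adding the second changes the perimeter by at most $-c\lambda^n+C\lambda_0^n$. We can therefore arrange, for some $\eta>0$, that the sets $\Omega\setminus D_\lambda^-$ and $\Omega\cup D_\lambda^+$ have perimeter at most $\Per(\Omega)+\eta$ for all $\lambda$, and at most $\Per(\Omega)-2\eta$ for $\lambda=1$.

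Let $F^-$ minimize perimeter among the sets between $\Omega\setminus D_1^-$ and $\Omega$. Let $F^+$ minimize perimeter among the sets between $\Omega$ and $\Omega\cup D_1^+$. We use the inequality
\begin{equation}\label{eq:submod}
\Per(F\cap F')+\Per(F\cup F')\le\Per(F)+\Per(F').
\end{equation}
It shows that $F^-\cup(\Omega\setminus D^-_\lambda)$ and $F^+\cap(\Omega\cup D_\lambda^+)$ are paths from $\Omega$ to $F^-$ and to $F^+$ along which the perimeter is at most $\Per(\Omega)+\eta$. Starting from $F^-$, first perform the outward deformation and then undo the inward one. Their supports are disjoint, so this joins $F^-$ to $F^+$ with perimeter at most $\Per(\Omega)-\eta$ throughout.

For $t\le t_0$, the sets $\Omega_t\cap F^-$ join the empty set to $F^-$. By (\ref{eq:submod}) and the minimality of $F^-$,
$$\Per(\Omega_t\cap F^-)\le\Per(\Omega_t)+\Per(F^-)-\Per(\Omega_t\cup F^-)\le\Per(\Omega_t).$$
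As $t\uparrow t_0$ we have $\Omega_t\cup F^-\to\Omega$. By lower semicontinuity, the middle expression has upper limit at most $\Per(F^-)\le\Per(\Omega)-2\eta$. With the assumption on the sweepout, the supremum of the perimeter along this path is less than $\Per(\Omega)$. The same holds for the path $\Omega_t\cup F^+$, $t\ge t_0$. The three paths together form a sweepout whose supremum is less than $\Per(\Omega)$.
\end{proof}

\end{document}
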